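\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem*{hypU}{Hypothesis (U)}
\newtheorem*{rem*}{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\X}{\mathbb X}
\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbf A_f}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\FEt}{\operatorname{FEt}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\hO}{\widehat{\mathcal O}}

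\title{Hodge--Tate period maps and Ihara's reciprocity law for compact Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a compact Shimura variety with basic uniformization at a prime $p$, and suppose that neither its group at $p$ nor the basic inner form has an anisotropic factor. We prove that a finite \'etale cover comes from a finite set with an action of the $p$-arithmetic group if and only if it splits equivariantly along the basic uniformization. This is a higher-dimensional form of Ihara's reciprocity law, valid at every level and for covers of every degree. The main ingredient is a Lefschetz theorem for the Hodge--Tate period map. As applications, we recover the fundamental group of the Shimura variety from its basic locus, and we compare the profinite completions and congruence kernels of $p$-arithmetic groups in definite and indefinite inner forms.
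\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a small congruence subgroup of $\mathrm{SL}_2(\Z[1/p])$, or of its analogue for an indefinite quaternion algebra split at $p$. Ihara \cite{Iha75,Iha82} showed that the subgroups of finite index in $\Gamma$ correspond to those connected finite \'etale covers of the associated curve over $\mathbb F_{p^2}$ in which all supersingular points split completely. This non-abelian reciprocity law describes the full profinite completion of $\Gamma$, whether or not $\Gamma$ has the congruence subgroup property.

One may ask whether the supersingular locus plays the same role in higher dimension. The question is of most interest for compact Shimura varieties, since the unresolved cases of the congruence subgroup problem concern anisotropic groups; see \cite{PR10}. We are not aware of an earlier general answer. Two difficulties arise. The supersingular locus may have large codimension in the special fiber, and a cover whose degree is divisible by $p$ need not extend to an \'etale cover of an integral model.

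Let $(\G,\X)$ be a Shimura datum whose Shimura varieties are proper of dimension $d\geq1$. Fix a prime $p$ and a neat compact open subgroup $K^p\leq\G(\Af^p)$, and put $G=\G_{\Q_p}$. We work over a complete algebraically closed field $C\supset\Q_p$ as in \S\ref{notation}. For $K\leq G(\Q_p)$ compact open, let $X_K$ be the Shimura variety of level $KK^p$ over $C$, and let
\[
\pi_\HT:X_\infty=\varprojlim_K X_K\longrightarrow\Fl
\]
be the Hodge--Tate period map. The flag variety $\Fl$ has a Newton stratification indexed by a finite subset of $B(G)$. Let $b$ be the basic element of this subset, $J$ the associated inner form of $G$, and $M_K$ the local Shimura variety of level $K$ attached to $b$. The open stratum $\Fl^b$ determines open subspaces $X_\infty^b\subset X_\infty$ and $X_K^b\subset X_K$, called the \emph{basic loci}. We set
\[
c=\min\{\langle2\rho,\nu_{b'}\rangle:\ b'\neq b,\ \Fl^{b'}\neq\varnothing\}\in\Z_{\geq1}\cup\{\infty\}.
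\]

\begin{hypU}
The group $Z(\G)(\Q)$ is discrete in $Z(\G)(\Af)$. There are an inner form $\G'$ of $\G$, with $\G'(\R)$ compact modulo center, $\G'_{\Af^p}\cong\G_{\Af^p}$ and $\G'_{\Q_p}\cong J$, and a $G(\Q_p)$-equivariant isomorphism
\[
X_\infty^b\cong\G'(\Q)\backslash\bigl(M_\infty\times\G(\Af^p)/K^p\bigr)
\]
compatible with change of $K^p$.
\end{hypU}

Such uniformizations go back to Rapoport and Zink \cite{RZ96}. The one above exists when $(\G,\X)$ is of abelian type, $p>2$ and $G$ is unramified \cite[Theorem~1.2]{She20}, \cite[\S3.1]{Han20}. For more general groups, see \cite{SW26}.

Choose a connected component $\X^+$ of $\X$. Under Hypothesis (U), double coset representatives give finite decompositions
\[
X_K(\mathbb C)=\coprod_i\Gamma_i\backslash\bigl(\X^+\times G(\Q_p)/K\bigr),
\qquad
X_K^b=\coprod_j\Lambda_j\backslash M_K,
\]
where $\Gamma_i\leq\G(\Q)$ and $\Lambda_j\leq\G'(\Q)$ are $p$-arithmetic groups, each with a natural homomorphism to $K^p$. We call a finite \'etale cover of $X_K$ \emph{$p$-arithmetic} if it corresponds to
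\[
\coprod_i\Gamma_i\backslash\bigl(\X^+\times G(\Q_p)/K\times S_i\bigr)
\]
for some finite $\Gamma_i$-sets $S_i$. We call a finite \'etale cover of $X_K^b$ \emph{split along the uniformization} if it is isomorphic to $\coprod_j\Lambda_j\backslash(M_K\times S'_j)$ for some finite $\Lambda_j$-sets $S'_j$.

\begin{mainthm}\label{A}
Assume Hypothesis \textup{(U)}. Suppose that every $\Q_p$-simple factor of $G^\ad$ and of $J^\ad$ on which the Hodge cocharacter is nontrivial is isotropic.
\begin{enumerate}
\item A finite \'etale cover of $X_K$ is $p$-arithmetic if and only if its restriction to $X_K^b$ is split along the uniformization.
\item The groups $\Gamma_i$ and $\Lambda_j$ may be indexed by the same set, and restriction to the basic locus is induced by continuous surjections of profinite completions
\[
r_i:\widehat\Lambda_i\longrightarrow\widehat\Gamma_i.
\]
Up to conjugation, these commute with the homomorphisms to $K^p$.
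\item If $c\geq3$, then every $r_i$ is an isomorphism.
\end{enumerate}
\end{mainthm}

\begin{rem*}\leavevmode
\begin{enumerate}
\item An anisotropic simple group over a $p$-adic field is of inner type $A$. The isotropy assumption is therefore automatic for all other types.
\item The theorem does not treat the anisotropic cases, and these include Ihara's own case of curves. There the basic locus at hyperspecial level is a union of discs, and the splitting condition has to involve Frobenius. We do not prove such a refinement.
\item Part (3) can fail when $c=2$; see \S\ref{unitary}.
\end{enumerate}
\end{rem*}

The proof of Theorem~\ref{A} is given in \S\ref{proofA}.

\subsection{Lefschetz theorems for the Hodge--Tate period map}

The following two results hold for every compact Shimura variety, including those of exceptional type, and at every prime. They do not require Hypothesis (U). We write $\FEt(Z)$ for the category of finite \'etale covers of $Z$.

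\begin{mainthm}\label{B}
For every $K$, the restriction functor $\FEt(X_K)\to\FEt(X_K^b)$ is fully faithful if $c\geq2$, and is an equivalence if $c\geq3$.
\end{mainthm}

\begin{mainthm}\label{C}
Let $X_\infty^0$ be a connected component of $X_\infty$. Let $W\subset\Fl$ be the common zero locus of $e$ sections of a positive power of the anticanonical bundle, and put $Z=X_\infty^0\cap\pi_\HT^{-1}(W)$.
\begin{enumerate}
\item If $e\leq d-1$, then $Z$ is connected and $\pi_1(Z)\to\pi_1(X_\infty^0)$ is surjective.
\item If $e\leq d-2$, then this homomorphism is an isomorphism.
\item For every finite abelian group $A$, the map $H^i(X_\infty^0,A)\to H^i(Z,A)$ is injective for $i\leq d-e$.
\end{enumerate}
\end{mainthm}

\begin{rem*}
The closest earlier results known to us concern the special fiber at hyperspecial level. There, ampleness of the Hodge bundle and Hasse invariants give connectedness and affineness statements for Ekedahl--Oort strata \cite{Oor01,GK19}. Arguments on that special fiber only see covers that extend to \'etale covers of the integral model. Theorems~\ref{B} and~\ref{C} concern the full fundamental group of the generic fiber, and Theorem~\ref{C} allows $p$-torsion coefficients.
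\end{rem*}

Both theorems are established in \S\ref{proofBC}.

\subsection{An overview of the proof}

The space $Z$ in Theorem~\ref{C} is usually not defined at any finite level. We show that a high $p$-power of its equations can nevertheless be approximated uniformly by algebraic sections at a finite level. Approximation modulo $p$ is the idea behind Scholze's substitutes for Hasse invariants \cite{Sch15}. We lift these sections to characteristic zero by an argument in the spirit of Keel \cite{Kee99}. Consequently, $Z$ has a cofinal family of neighborhoods that are swept out by algebraic complete intersections parametrized by a polydisc. The classical Lefschetz theorem applies to each member of the family, and this yields Theorem~\ref{C}.

The complement of $\Fl^b$ need not be an analytic subvariety. It does have codimension at least $c$ when dimension is measured by residue fields. Thus $\Fl^b$ contains many complete intersection curves when $c\geq2$, and many such surfaces when $c\geq3$. Applying Theorem~\ref{C} to those that pass through prescribed points gives Theorem~\ref{B}.

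Finally, a cover is $p$-arithmetic exactly when it has a descent datum along the Hecke correspondences at $p$. By Theorem~\ref{B}, such a datum can be constructed on the basic locus. There it amounts to an equivariant cover of the admissible period domain, and we show that this domain is simply connected under the assumption on $G$.

In \S\ref{thin}, we prove the required facts about open subsets of affine space. In \S\ref{towers}, we prove the Lefschetz theorems for an arbitrary tower of \'etale covers. In \S\ref{shimura}, we apply them to Shimura varieties. The reciprocity law and its applications occupy \S\S\ref{proofA}--\ref{applications}.

\subsection{Notation and conventions}\label{notation}

\begin{itemize}
\item We fix a complete algebraically closed extension $C$ of $\Q_p$ with $|C^\times|=\R_{>0}$, and embeddings of $\overline\Q$ into $C$ and $\mathbb C$. An \emph{extension} of $C$ is always complete and algebraically closed.
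\item Rigid spaces are regarded as Berkovich spaces or as diamonds. Topological statements refer to the spaces of rank one points. Connected spaces are nonempty.
\item For a point $x$ of an analytic space over an extension $C'$, let $t(x)$ be the transcendence degree of the residue field of $\mathcal H(x)$ over that of $C'$. It is at most the dimension of the space. If $f$ has fibers of dimension at most $r$, then
\[
t(f(x))\leq t(x)\leq t(f(x))+r.
\]
\item Fundamental groups classify finite \'etale covers. \emph{Simply connected} means connected with trivial fundamental group.
\item Finite \'etale covers and \'etale cohomology commute with cofiltered limits of spatial diamonds \cite[Propositions~11.23 and~14.9]{Sch17}. The finite \'etale covers of an affinoid perfectoid space $\operatorname{Spa}(R,R^+)$ depend only on $R$. We also use GAGA, and the invariance of $\FEt$ of a projective variety under extension of algebraically closed fields.
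\end{itemize}

\section{Finite \'etale covers and closed sets of small dimension}\label{thin}

\subsection{Large open sets}

\begin{defi}
Let $P$ be a smooth variety over $C$ of pure dimension $m$. A closed subset $N$ of its analytification has \emph{codimension at least $r$} if $t(z)\leq m-r$ for every extension $C'$ and every $z\in N_{C'}$. An open subset of $\A^m_{C'}$ is \emph{large} if it contains every point $x$ with $t(x)=m$.
\end{defi}

Finite intersections of large sets are large.

\begin{lm}\label{large}
A large subset $U\subset\A^m_{C'}$ is connected, and it contains a point of $C^m$.
\end{lm}

\begin{proof}
For $a\in(C')^m$ and $r>0$, let $\eta(a,r)$ be the Gauss point of the polydisc with center $a$ and radius $r$. Since $r\in|C^\times|$, we have $t(\eta(a,r))=m$, so this point lies in $U$. As $r$ increases from $0$, these points form a path starting at $a$. The paths from any two centers eventually meet. Every connected component of $U$ is open and therefore contains a $C'$-point, so $U$ is connected.

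A neighborhood of $\eta(0,1)$ contains the locus $|f|=1$ in the unit polydisc for some polynomial $f$ of Gauss norm one. The residue field of $C$ is infinite, so this locus contains a point of $\mathcal O_C^m$.
\end{proof}

\subsection{Spreading out}

Let $\mathbb D$ be the closed unit disc. In the next lemma, $T$ is an open subset of an affine space or a closed polydisc, over an extension of $C$.

\begin{lm}\label{spread}\leavevmode
\begin{enumerate}
\item Let $\mathcal Z\to T$ be a quasicompact and quasiseparated morphism of locally spatial diamonds, and let $Y_1,Y_2\in\FEt(\mathcal Z)$. An isomorphism $Y_1\cong Y_2$ on a geometric fiber extends over an \'etale neighborhood of the corresponding point of $T$. The extension is unique after shrinking.
\item Let $Y\in\FEt(T\times\mathbb D)$. The set $T^s$ of points over which $Y$ is trivial on the geometric fiber is open. Over $T^s\times\mathbb D$, the cover $Y$ is the pullback of $Y|_{T^s\times\{0\}}$.
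\end{enumerate}
\end{lm}

\begin{proof}
Consider affinoid neighborhoods $T'$ of the geometric point inside its \'etale neighborhoods. The limit of the spaces $\mathcal Z\times_TT'$ differs from the geometric fiber only in its rings of integral elements. Part (1) follows from the limit properties in \S\ref{notation}.

For (2), apply (1) to $Y$ and the pullback of $Y|_{T\times\{0\}}$. Normalize the resulting local isomorphisms to be the identity on the zero section. They are then unique, because $\mathbb D$ is geometrically connected, and so they glue.
\end{proof}

\subsection{Simple connectedness}

The next argument is a variant of the usual proof that rationally connected varieties are simply connected. We use L\"utkebohmert's theorem that the analytic affine line over $C'$ has no nontrivial connected finite \'etale cover \cite{Lut93}.

\begin{prop}\label{sc}
Let $P$ be an affine space or a flag variety over $C$. If $N\subset P$ is closed of codimension at least $2$, then $U=P\smallsetminus N$ is simply connected.
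\end{prop}

\begin{proof}
Suppose first that $P=\A^m$. Then $U$ is large, hence connected. Let $Y\in\FEt(U)$. For $x\in U(C')$, let $U_x\subset\A^m_{C'}$ consist of those $y$ for which the geometric disc
\[
\tau\longmapsto x+\tau(y-x),\qquad|\tau|\leq1,
\]
lands in $U$ and pulls $Y$ back to a trivial cover. By compactness of $\mathbb D$ and Lemma~\ref{spread}(2), the set $U_x$ is open. Comparing $\tau=0$ with $\tau=1$ shows that $Y$ is trivial on $U_x$.

We claim that $U_x$ is large. Suppose $t(y)=m$. The direction of $y-x$ is a point of $\PP^{m-1}_{C'}$ with $t=m-1$. Every point $z\neq x$ in the image of the line through $x$ and $y$ has this direction, so $t(z)\geq m-1$. The entire affine line therefore avoids $N_{C'}$. By L\"utkebohmert's theorem, $Y$ is trivial on it. This proves the claim.

The sets $U_x$ with $x\in U(C)$ cover $U$. Indeed, represent a point of $U$ by $y\in U(C')$. By Lemma~\ref{large}, the set $U_y$ contains some $x\in C^m$. The defining condition is symmetric in $x$ and $y$, so $y\in U_x$.

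All these sets contain $\eta(0,1)$, and their pairwise intersections are connected. Normalize their trivializations at one geometric point above $\eta(0,1)$. They then agree on the intersections, so $Y$ is trivial.

A flag variety is covered by big cells, and any two of these meet in a large subset of each. All big cells contain a fixed point with $t=\dim P$. The same gluing argument completes the proof.
\end{proof}

\section{Lefschetz theorems for towers of \'etale covers}\label{towers}

\begin{setup}
Let $S_0\leftarrow S_1\leftarrow\cdots$ be a tower of finite \'etale maps of connected smooth projective varieties over $C$, of dimension $d$. Put $S_\infty=\varprojlim S_n$. Let $L$ be an ample line bundle on $S_0$, and use the same letter for its pullbacks. We write $\hO$ for the completed structure sheaf on the pro-\'etale site.
\end{setup}

This setup is preserved by extension of $C$ and by passage to a connected finite \'etale cover of $S_\infty$.

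\subsection{Algebraic approximation}

For a tuple $s=(s_j)$ of sections of a line bundle, put $\|s\|=\max_j|s_j|$ in a local trivialization. All inequalities below are homogeneous, so the trivialization is irrelevant.

\begin{prop}\label{approx}
Suppose that $s_0,\dots,s_N\in H^0(S_\infty,L\otimes\hO)$ have no common zero, and let $\delta>0$. There exist $n$, a power $q$ of $p$, and algebraic sections $\sigma_j\in H^0(S_n,L^q)$ such that
\[
|\sigma_j-s_j^q|\leq\delta\|s\|^q\qquad\text{on }S_\infty.
\]
\end{prop}

\begin{proof}
\emph{Step 1: local approximation.}
Let $x\in S_\infty$ have images $x_n\in S_n$, and put $H_\infty=\bigcup_n\mathcal H(x_n)$. At a geometric point above $x$, the value of $s_j$ is fixed by the absolute Galois group of $H_\infty$. By Ax's theorem \cite{Ax70}, it is defined over the completion of $H_\infty$. Hence, for large $n$, there are sections $u_j$ of $L$ near $x_n$ such that $|u_j-s_j|<|p|\|s\|$ at $x$. These inequalities persist on a neighborhood of $x$.

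The space of rank one points of $S_\infty$ is compact and is the limit of those of the $S_n$. We thus obtain a single $n$, a finite affinoid cover $(V_\alpha)$ of $S_n$, and sections $u_j^\alpha\in H^0(V_\alpha,L)$ such that
\begin{equation}\label{local}
|u_j^\alpha-s_j|\leq|p|\|s\|\qquad\text{above }V_\alpha.
\end{equation}
After refining the cover, one of the $u_j^\alpha$, denoted $v^\alpha$, has absolute value $\|s\|$ everywhere above $V_\alpha$.

\emph{Step 2: a formal model.}
The functions
\[
u_j^\alpha/v^\beta,\qquad (u_j^\alpha-u_j^\beta)/(pv^\beta)
\]
are bounded by one on $V_\alpha\cap V_\beta$. Take a flat projective model of $S_n$ defined by a very ample power of $L$. By Raynaud's theory \cite{BL93}, it has an admissible formal blow-up $\mathfrak S$ on which the $V_\alpha$ come from formal opens and these functions are regular. The $v^\alpha$ generate a line bundle $\mathfrak L$ with generic fiber $L$. The $u_j^\alpha$ glue modulo $p$ and generate $\mathfrak L/p$. In particular, $\mathfrak L$ is nef on the special fiber.

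Being a blow-up of a projective model, $\mathfrak S$ carries an ample line bundle $\mathfrak A$ with generic fiber $L^a$ for some $a>0$. By Fujita's vanishing theorem \cite{Fuj83}, after replacing $\mathfrak A$ by a power, the bundles $\mathfrak A\otimes\mathfrak L^m$ have no higher cohomology on the special fiber for any $m\geq0$. By cohomology and base change, the same is true modulo $p$. Successive lifting then shows that every section of such a bundle modulo a power of $p$ lifts to $\mathfrak S$.

\emph{Step 3: lifting.}
Choose $r\geq0$ with $p^r\mathfrak L^a\subset\mathfrak A\subset p^{-r}\mathfrak L^a$. For $q=p^k\geq a$, put $\mathfrak M=\mathfrak A\otimes\mathfrak L^{q-a}$. Then
\[
p^r\mathfrak L^q\subset\mathfrak M\subset p^{-r}\mathfrak L^q,
\]
and $r$ is independent of $k$. The sections $(u_j^\alpha)^q$ agree modulo $p^{k+1}\mathfrak L^q$. Hence the sections $p^r(u_j^\alpha)^q$ glue to a section of $\mathfrak M/p^{k+1}$. Lift it to $\mathfrak S$ and divide by $p^r$. The resulting section $\sigma_j$ is algebraic by GAGA, and
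\[
\sigma_j-(u_j^\alpha)^q\in p^{k+1-2r}\mathfrak L^q.
\]
By \eqref{local}, we also have $|(u_j^\alpha)^q-s_j^q|\leq|p|^{k+1}\|s\|^q$. It suffices to take $k$ large.
\end{proof}

\subsection{Zero loci at infinite level}

We recall the classical Lefschetz theorem in the following form \cite[Theorem~9.1]{FL81}, \cite[Part~II, \S1.2]{GM88}. Let $S$ be a connected smooth complex projective variety of dimension $d$, let $\varphi:S\to\PP^N$ be finite, and let $\Pi$ be a linear subspace of codimension $e\leq d$. Then the pair $(S,\varphi^{-1}\Pi)$ is $(d-e)$-connected. No genericity of $\Pi$ is required.

It follows that, over any algebraically closed field of characteristic zero, $\varphi^{-1}\Pi$ is nonempty and restriction is injective on $H^i(-,A)$ for $i\leq d-e$ and finite $A$. Moreover, $\varphi^{-1}\Pi$ is connected if $e\leq d-1$, and it has the same finite \'etale covers as $S$ if $e\leq d-2$.

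\begin{thm}\label{lef}
Let $h_1,\dots,h_e\in H^0(S_\infty,L\otimes\hO)$, with $e\leq d$, and let $Z$ be their common zero locus. Then $Z$ is nonempty, and the following hold.
\begin{enumerate}
\item If $e\leq d-1$, the preimage of $Z$ in every connected finite \'etale cover of $S_\infty$ is connected.
\item If $e\leq d-2$, then $\FEt(S_\infty)\to\FEt(Z)$ is an equivalence.
\item For finite abelian $A$ and $i\leq d-e$, the map $H^i(S_\infty,A)\to H^i(Z,A)$ is injective.
\end{enumerate}
\end{thm}

\begin{proof}
Replacing $L$ and the $h_i$ by powers, we may choose sections $s=(s_0,\dots,s_N)$ generating $L$. For $\lambda\in C^\times$, let
\[
T_\lambda=\{|h_i|\leq|\lambda|\|s\|\text{ for all }i\}\subset S_\infty.
\]
This quasicompact subspace descends to $T_{\lambda,n}\subset S_n$ for large $n$, and $Z=\varprojlim_{\lambda,n}T_{\lambda,n}$.

Apply Proposition~\ref{approx}, with $\delta<|p|$, to the tuple $s'=(s,h_1/\lambda,\dots,h_e/\lambda)$. Denote the approximations by $x_0,\dots,x_N,y_1,\dots,y_e$. They have no common zero, and they define a finite morphism $S_n\to\PP^{N+e}$ because $L^q$ is ample. The level $n$ may be taken as large as we wish. Put
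\[
T=\{|y_i|\leq|p|\|x\|\text{ for all }i\}\subset S_n.
\]
On $Z$, we have $\|x\|=\|s\|^q$ and $|y_i|\leq\delta\|s\|^q$. Thus $Z$ maps into $T$. Above $T$, we have $|h_i/\lambda|^q\leq|p|\|s'\|^q$. This forces $\|s'\|=\|s\|$ and $|h_i|<|\lambda|\|s\|$. Therefore the projection from $Z$ factors as
\begin{equation}\label{factor}
Z\longrightarrow T\subset T_{\lambda,n}.
\end{equation}

Let $B$ be the closed polydisc of matrices $a=(a_{ij})$ with $|a_{ij}|\leq|p|$, and put
\[
\mathcal W=\Bigl\{y_i=\sum_ja_{ij}x_j\text{ for all }i\Bigr\}\subset S_n\times B.
\]
The map $\mathcal W\to B$ is proper, and the classical Lefschetz theorem applies to all its geometric fibers $W_a$. The other projection has image $T$. On the part of $T$ where $|x_j|$ is maximal, one can solve for the $j$th column of $a$. There $\mathcal W\to T$ is the projection from a product with a closed polydisc.

In particular, every $T_\lambda$ is nonempty, so $Z$ is nonempty by compactness. If $e\leq d-1$, the fibers $W_a$ are connected. Hence $\mathcal W$ and $T$ are connected. A decomposition of $Z$ into two open and closed subsets extends to some $T_{\lambda,n}$, so \eqref{factor} shows that $Z$ is connected. Applying this to connected covers of $S_\infty$ proves (1).

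A cohomology class on $S_\infty$ that vanishes on $Z$ comes from a class on some $S_n$ that vanishes on $T_{\lambda,n}$. It therefore vanishes on $W_0$. This proves (3).

Suppose now that $e\leq d-2$. Full faithfulness in (2) follows from (1). By \eqref{factor}, every cover of $Z$ is the pullback of some $Y\in\FEt(T)$, for suitable choices above. Let $Y_0\in\FEt(S_n)$ be the extension of $Y|_{W_0}$. It remains to show that $Y\cong Y_0$ on $T$.

Consider the \'etale sheaf on $B$ given by
\[
\mathcal I(B')=\Isom_{\mathcal W\times_BB'}(Y,Y_0).
\]
At a geometric point $a$, the cover $Y|_{W_a}$ is the restriction of some $Y_a\in\FEt(S_n)$. By Lemma~\ref{spread}(1), we may identify $Y$ with $Y_a$ over an \'etale neighborhood of $a$. On this neighborhood, the natural map from the constant sheaf $\Isom_{S_n}(Y_a,Y_0)$ to $\mathcal I$ is bijective on stalks, by the same lemma and the classical Lefschetz theorem. Thus $\mathcal I$ is a finite \'etale cover of $B$. Its fiber at $0$ is nonempty.

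Take a geometric disc in $B$ on which only the entry $a_{ij}$ varies. The corresponding varieties $W_a$ have a common point $z$: their intersection with $\{x_j=0\}$ is independent of $a$, and it is nonempty since $e+1\leq d$. Each $W_a$ is connected, so evaluation at $z$ embeds the restriction of $\mathcal I$ to the disc in a constant cover. This restriction is therefore trivial.

Applying Lemma~\ref{spread}(2) to one coordinate after another, we conclude that $\mathcal I$ is trivial. A section gives an isomorphism $Y\cong Y_0$ on $\mathcal W$. It descends to $T$, because $\mathcal W\to T$ is locally a product with a geometrically connected polydisc.
\end{proof}

\subsection{Preimages of open sets}

\begin{thm}\label{open}
Let $P$ be a smooth projective variety of dimension $d$ with a very ample line bundle $\mathcal H$. Let $\pi:S_\infty\to P$ be a morphism of diamonds with $\pi^*\mathcal H\cong L\otimes\hO$. Let $N\subset P$ be closed, and put $U=P\smallsetminus N$ and $S_U=\pi^{-1}(U)$. Then
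\[
\FEt(S_\infty)\longrightarrow\FEt(S_U)
\]
is fully faithful if $N$ has codimension at least $2$, and is an equivalence if $N$ has codimension at least $3$.
\end{thm}

\begin{proof}
Let $r\in\{2,3\}$ be the assumed bound on the codimension. We may suppose that $N\neq\varnothing$, so $d\geq r$. Put $e=d-r+1$ and $V=H^0(P,\mathcal H^3)$. Any four distinct geometric points impose independent conditions on $V$.

Let $\Sigma\subset U(C')$ have at most three elements, and let $V_\Sigma\subset V_{C'}$ be the space of sections vanishing on $\Sigma$. Let $T_\Sigma$ be the subset of the affine space $V_\Sigma^e$ consisting of tuples with no common zero on $N$. It is open, since $N$ is compact. It is also large. Indeed, over $P\smallsetminus\Sigma$, the incidence variety is a vector bundle of rank $\dim V_\Sigma^e-e$. Thus a point $h\notin T_\Sigma$ satisfies
\[
t(h)\leq(d-r)+\dim V_\Sigma^e-e<\dim V_\Sigma^e.
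\]
By Lemma~\ref{large}, the set $T_\Sigma$ is connected and has $C'$-points. For a geometric point $h$ of $T_\Sigma$, write $Z_h\subset S_U$ for the zero locus of $\pi^*h$. Theorem~\ref{lef} applies to $Z_h$.

Let $Y\in\FEt(S_\infty)$ be connected. Any two geometric points of $Y|_{S_U}$ lie over a common $Z_h$, and $Y|_{Z_h}$ is connected. Hence $Y|_{S_U}$ is connected. This proves full faithfulness.

Suppose from now on that $r=3$, and let $Y\in\FEt(S_U)$ be arbitrary. We claim that
\begin{equation}\label{components}
\pi_0(Y|_{Z_h})\longrightarrow\pi_0(Y)\quad\text{is bijective for }h\in T_\varnothing(C).
\end{equation}
Granting this, and applying it to fiber products, we see that $\FEt(S_U)\to\FEt(Z_h)$ is fully faithful. Its composite with $\FEt(S_\infty)\to\FEt(S_U)$ is an equivalence by Theorem~\ref{lef}(2). The theorem follows. We prove \eqref{components} in two steps.

\emph{Step 1: an equivalence relation.}
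Take at most three points of $Y(C')$, with image $\Sigma$ in $U$. For each geometric $h\in T_\Sigma$, the connected components of $Y|_{Z_h}$ partition these points. We show that this partition is independent of $h$.

Let $\mathcal Z\to T_\Sigma$ be the family of the $Z_h$. By Theorem~\ref{lef}(2), the cover $Y|_{Z_h}$ is the restriction of some $Y'\in\FEt(S_\infty)$. By Lemma~\ref{spread}(1), the pullbacks of $Y$ and $Y'$ to $\mathcal Z$ are isomorphic over a connected \'etale neighborhood $T'$ of $h$. For every geometric $h'\in T'$, the components of $Y|_{Z_{h'}}$ are then the restrictions of the components of $Y'$. Each chosen point defines a section over $T'$, which stays in one component of $Y'$. The partition is thus locally constant, and hence constant on $T_\Sigma$.

Declare $y\sim y'$ if the two points lie in the same component of $Y|_{Z_h}$ for one, equivalently every, $h$ as above whose zero locus contains their images. The case of three points shows that this relation is transitive. It is compatible with extension of $C'$.

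Fix $z_0\in S_U(C)$. Since each $Z_h$ is connected, every geometric point of $Y$ is equivalent to a point over $z_0$. The points over $z_0$ are defined over $C$, so the class of a geometric point depends only on its underlying point. We obtain a finite partition $Y=\coprod Y_i$. By construction, it induces on each $Y|_{Z_h}$ the partition into connected components. In particular, each $Y_i$ is connected.

\emph{Step 2: the classes are open.}
Let $y\in Y_i$. The map $\pi$ is not constant on $S_U(C)$, because $T_\varnothing$ contains $C$-rational tuples that do not vanish at a prescribed point, and $C$-points are dense in $S_U$. Choose $z_1\in S_U(C)$ whose image in $P$ differs from that of $y$. Choose $y_1\in Y_i$ above $z_1$, and take $\Sigma=\{\pi(z_1)\}$.

In $Y\times_{S_U}\mathcal Z$, let $\Omega$ be the union of the components containing $y_1$ in the geometric fibers over $T_\Sigma$. The local description in Step 1 shows that $\Omega$ is open. Its image in $Y$ is contained in $Y_i$ and contains $y$. Away from $\pi^{-1}(\Sigma)$, the projection $\mathcal Z\to S_U$ is that of an open subset of a vector bundle, so it is open. Hence $Y_i$ is a neighborhood of $y$.

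The $Y_i$ are therefore the connected components of $Y$, which proves \eqref{components}.
\end{proof}

\section{Period maps and Newton strata}\label{shimura}

\subsection{The period maps}

We return to the notation of the introduction. Let $\mu$ be the Hodge cocharacter. The Hodge--Tate period map was constructed in \cite{Sch15} and \cite[Theorem~2.1.3]{CS17} for data of Hodge type. For an arbitrary datum, it exists as a $G(\Q_p)$-equivariant morphism of diamonds, and it pulls equivariant vector bundles attached to representations of the Levi subgroup back to automorphic vector bundles; see \cite[\S4.4]{BP21} and \cite[\S4.2]{RC22}. Together with the Kodaira--Spencer isomorphism, this gives
\begin{equation}\label{canonical}
\pi_\HT^*\omega_\Fl^{-1}\cong\omega_{X_K}\otimes\hO
\end{equation}
over $C$. The bundle $\omega_\Fl^{-1}$ is very ample. The bundle $\omega_{X_K}$ is ample, because $X_K(\mathbb C)$ is a union of compact free quotients of a bounded symmetric domain.

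A point of $\Fl$ determines a modification of the trivial $G$-bundle on the Fargues--Fontaine curve. The stratum $\Fl^{b'}$ is the locus where the modified bundle is $\mathcal E_{b'}$ \cite[\S3.5]{CS17}. Modifications of $\mathcal E_b$ of the opposite type are parametrized by a second flag variety $\mathcal F$, also of dimension $d$. The \emph{admissible locus} $\mathcal F^a\subset\mathcal F$ is the open set where the result is trivial. The Grothendieck--Messing period map
\begin{equation}\label{GM}
M_\infty\longrightarrow\mathcal F^a
\end{equation}
is a $J(\Q_p)$-equivariant $G(\Q_p)$-torsor \cite[Lectures~23--24]{SW20}.

\subsection{Codimension estimates}

For $b'\in B(G)$, put $\delta(b')=\langle2\rho,\nu_{b'}\rangle$. The next estimate is due to Caraiani and Scholze \cite[Propositions~4.2.19 and~4.2.23]{CS17}; see also \cite[\S5]{CFS21}. We recall the argument, since we need it over every extension of $C$.

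\begin{lm}\label{dimension}
If $z\in\Fl^{b'}_{C'}$, then $t(z)\leq d-\delta(b')$. The same inequality holds at a point of $\mathcal F_{C'}$ where the modification of $\mathcal E_b$ is isomorphic to $\mathcal E_{b'}$.
\end{lm}

\begin{proof}
The space of modifications between the trivial bundle and $\mathcal E_{b'}$ is an $\Aut(\mathcal E_{b'})$-torsor over $\Fl^{b'}$. Through its other period map, it is also pro-\'etale over a flag variety of dimension $d$. Let $C_1$ be a completed algebraic closure of $\mathcal H(z)$, and lift $z$ to a $C_1$-point $m$ of this space.

The identity component of $\Aut(\mathcal E_{b'})$ is a successive extension of positive Banach--Colmez spaces of total dimension $\delta(b')$ \cite[Proposition~III.5.1]{FS24}. Over $C_1$, it is thus built by successive extensions from finite-dimensional $\Q_p$-vector spaces and $\delta(b')$ affine lines. Choosing Gauss points in these lines successively, we find a geometric point $\gamma$ such that every extension of $C_1$ over which $\gamma$ is defined has residue transcendence degree at least $\delta(b')$ over $C_1$.

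The point $\gamma m$ is defined over the completed algebraic closure $C_2$ of the residue field of its image under the other period map. The field $C_2$ has residue transcendence degree at most $d$ over $C'$. It contains $C_1$, since $\gamma m$ lies above $z$. Both $m$ and $\gamma m$ are then defined over $C_2$, and hence so is $\gamma$. Therefore $t(z)+\delta(b')\leq d$.

Twisting by the basic bundle $\mathcal E_b$ identifies $G$-bundles with $J$-bundles and preserves $\delta$. The second assertion is the first one for $J$ and the opposite cocharacter.
\end{proof}

\begin{lm}\label{two}
Let $H$ be an adjoint $\Q_p$-simple group. Let $b'\in B(H)$ be non-basic, and let $b_0$ be the basic element with the same Kottwitz invariant. If the inner form $H_{b_0}$ is isotropic, then $\delta(b')\geq2$.
\end{lm}

\begin{proof}
By Shapiro's lemma and inner twisting, we may assume that $H$ is absolutely simple and quasisplit over a finite extension of $\Q_p$. Let $P=MN$ be the standard parabolic subgroup determined by $\nu_{b'}$. Then $b'$ comes from a basic element of $B(M)$. Every slope of the isocrystal $\operatorname{Lie}N$ contributes a positive integer to $\delta(b')$.

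Suppose $\delta(b')=1$. There is then a single slope, so $N$ is abelian. Thus $P$ corresponds to a single cominuscule simple root $\alpha$, which is fixed by the Galois group.

Let $\omega$ be the associated fundamental weight, and let $o$ be its order modulo the root lattice. The character group of $M$ is $\Z\cdot o\omega$. The character $\det\operatorname{Lie}N$ equals $f\omega$, where $f$ is the Fano index of $H/P$. Rational characters of $M$ pair integrally with $\nu_{b'}$, and $\langle f\omega,\nu_{b'}\rangle=1$. Hence $f=o$. The possibilities are as follows.
\[
\begin{array}{c|c|c}
H/P&f&o\\ \hline
\mathrm{Gr}(k,n)&n&n/\gcd(k,n)\\
\text{quadric of dimension }m\geq3&m&\leq2\\
\text{Lagrangian Grassmannian of type }C_n,\ n\geq3&n+1&\leq2\\
\text{spinor variety of type }D_n,\ n\geq4&2n-2&\leq4\\
\text{type }E_6&12&3\\
\text{type }E_7&18&2
\end{array}
\]
Only the first row can occur, and $\gcd(k,n)=1$. A nontrivial diagram automorphism would move $\alpha$, so $H=\mathrm{PGL}_n$.

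The element $b'$ is represented by a sum of isoclinic isocrystals of ranks $k$ and $n-k$, say of degrees $d_1$ and $d_2$. Then
\[
1=\delta(b')=nd_1-k(d_1+d_2).
\]
Thus $d_1+d_2$ is prime to $n$, and $H_{b_0}$ is the adjoint group of a division algebra. This contradicts isotropy.
\end{proof}

\begin{cor}\label{localcor}
Under the isotropy assumption of Theorem~\ref{A}, we have $c\geq2$, and $\mathcal F^a$ is simply connected.
\end{cor}

\begin{proof}
The function $\delta$ is additive over the simple factors of $G^\ad$. A modification changes nothing on a factor where $\mu$ is trivial. The elements occurring in $\Fl$ have the same Kottwitz invariant as $b$, so Lemma~\ref{two} and the assumption on $J$ give $c\geq2$.

The elements occurring in $\mathcal F$ have trivial Kottwitz invariant, and the only basic one is trivial. Lemmas~\ref{dimension} and~\ref{two}, with the assumption on $G$, show that $\mathcal F\smallsetminus\mathcal F^a$ has codimension at least $2$. Now apply Proposition~\ref{sc}.
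\end{proof}

\begin{rem*}
Gleason and Louren\c{c}o \cite{GL22} used dimension estimates for Newton strata to prove that admissible loci are connected. For period domains over finite fields, the fundamental group was determined by Orlik \cite{Orl}.
\end{rem*}

\subsection{Proof of the Lefschetz theorems}\label{proofBC}

Choose a cofinal chain of open normal subgroups $K_n$ of $K$, with $K_0=K$. A connected component of $X_\infty$ is the limit of connected components $S_n\subset X_{K_n}$. These form a Galois tower as in \S\ref{towers}.

\begin{proof}[Proof of Theorem~\ref{C}]
Apply Theorem~\ref{lef}, using \eqref{canonical}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
We work with one connected component $S_0$ of $X_K$, and denote basic loci by a superscript $b$. By Lemma~\ref{dimension}, the complement of $\Fl^b$ has codimension at least $c$. Theorem~\ref{open} therefore applies to $S_\infty^b\subset S_\infty$.

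Suppose $c\geq2$, and let $Y\in\FEt(S_0)$ be connected. A connected component of $Y\times_{S_0}S_\infty$ surjects onto $Y$. Its basic locus is connected and surjects onto $Y^b$. Thus $Y^b$ is connected, which proves full faithfulness.

Suppose $c\geq3$, and let $Y\in\FEt(S_0^b)$. Its pullback to $S_\infty^b$ extends to $S_\infty$, and the extension descends to some $Y'\in\FEt(S_n)$. The cover $\Isom(Y,Y')$ of $S_n^b$ has a section over the connected pro-Galois cover $S_\infty^b$. By Galois theory, it has a section over $S_m^b$ for some $m\geq n$.

So the pullback of $Y$ to $S_m^b$ extends to $S_m$. By full faithfulness, its descent datum for the finite Galois cover $S_m\to S_0$ extends as well. Descending gives the required extension of $Y$.
\end{proof}

\section{Proof of the reciprocity law}\label{proofA}

We now assume the hypotheses of Theorem~\ref{A}. Consider the quotient stacks
\[
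\mathcal X=[X_\infty/G(\Q_p)],\qquad\mathcal X^b=[X_\infty^b/G(\Q_p)].
\]
By neatness and the assumption on the center, $X_\infty\to X_K$ is a $K$-torsor. Hence $X_K\to\mathcal X$ is an \'etale atlas, and
\begin{equation}\label{hecke}
X_K\times_{\mathcal X}X_K=\coprod_{g\in K\backslash G(\Q_p)/K}X_{K\cap gKg^{-1}}.
\end{equation}
The triple fiber product is likewise a disjoint union of Shimura varieties of finite level. The corresponding fiber products for $X_K^b\to\mathcal X^b$ are the basic loci of these varieties.

\begin{lm}\label{categories}
There are equivalences
\[
\FEt(\mathcal X)\simeq\prod_i\{\text{finite }\Gamma_i\text{-sets}\},
\qquad
\FEt(\mathcal X^b)\simeq\prod_j\{\text{finite }\Lambda_j\text{-sets}\}.
\]
The covers of $X_K$ pulled back from $\mathcal X$ are exactly the $p$-arithmetic covers. The covers of $X_K^b$ pulled back from $\mathcal X^b$ are exactly those split along the uniformization.
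\end{lm}

\begin{proof}
An object of $\FEt(\mathcal X)$ is a cover of $X_K$ with a descent datum on \eqref{hecke}. By GAGA and the Riemann existence theorem, this is the same as a finite covering space of $X_K(\mathbb C)$ with the corresponding descent datum. The complex Hecke groupoid presents the quotient
\[
\bigl[\G(\Q)\backslash(\X\times\G(\Af^p)/K^p)\bigr]=\coprod_i[\Gamma_i\backslash\X^+].
\]
The first equivalence follows because $\X^+$ is contractible.

By Hypothesis (U) and \eqref{GM}, we have
\[
\mathcal X^b=\coprod_j[\Lambda_j\backslash\mathcal F^a].
\]
The second equivalence follows from Corollary~\ref{localcor}. Pulling back to the two atlases gives the covers described in the introduction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Corollary~\ref{localcor}, we have $c\geq2$. Apply Theorem~\ref{B} to $X_K$, to the terms of \eqref{hecke}, and to the terms of the triple fiber product. For $Y\in\FEt(X_K)$, we find that restriction is a bijection between descent data on $Y$ relative to $\mathcal X$ and descent data on $Y|_{X_K^b}$ relative to $\mathcal X^b$. Indeed, the isomorphisms on the double fiber product extend uniquely, and the cocycle condition can be checked on the basic loci. Together with Lemma~\ref{categories}, this proves (1).

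The same argument applies to morphisms, so the functor
\[
\FEt(\mathcal X)\longrightarrow\FEt(\mathcal X^b)
\]
is fully faithful. Considering sections of the constant cover with two sheets, we see that it identifies the connected components of the two stacks. This gives the common indexing in (2).

On each component, the functor is a fully faithful exact functor between Galois categories. By Lemma~\ref{categories}, it is induced by a continuous surjection $r_i:\widehat\Lambda_i\to\widehat\Gamma_i$. The homomorphisms to $K^p$ classify the tower of prime-to-$p$ level structures and its restriction to the basic locus. They are therefore compatible with $r_i$, up to conjugation. This proves (2).

If $c\geq3$, every cover of $X_K^b$ extends to $X_K$, and we have seen that descent data extend. The functor is then an equivalence, which proves (3).
\end{proof}

\section{Applications}\label{applications}

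\subsection{Congruence kernels of inner forms}

For $\Delta=\Gamma_i$ or $\Lambda_i$, define the congruence kernel
\[
\mathcal C(\Delta)=\ker\bigl(\widehat\Delta\longrightarrow K^p\bigr).
\]

\begin{cor}\label{kernel}
Under the hypotheses of Theorem~\ref{A}, the map $r_i$ induces a surjection $\mathcal C(\Lambda_i)\to\mathcal C(\Gamma_i)$. It is an isomorphism if $c\geq3$.
\end{cor}

\begin{proof}
By Theorem~\ref{A}(2), the map $r_i$ is surjective and $\mathcal C(\Lambda_i)=r_i^{-1}\mathcal C(\Gamma_i)$. The last assertion follows from Theorem~\ref{A}(3).
\end{proof}

Thus, when $c\geq3$, the congruence subgroup problems for the indefinite group $\Gamma_i$ and the definite group $\Lambda_i$ are equivalent. The comparison uses no information about either kernel.

\subsection{Unitary groups at inert places}\label{unitary}

Let $E/F$ be a CM extension with $F\neq\Q$. Let $V$ be a Hermitian space of dimension $n\geq3$, of signature $(n-1,1)$ at one real place $\tau$ and definite at the others. Take $\G=\operatorname{Res}_{F/\Q}\mathrm U(V)$, with its usual Shimura datum of abelian type. Its Shimura varieties are unions of compact ball quotients.

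Suppose that $p>2$, that $G$ is unramified, and that the place $v\mid p$ of $F$ determined by $\tau$ and the fixed embeddings is inert in $E$. Then Hypothesis (U) holds with $\G'=\operatorname{Res}_{F/\Q}\mathrm U(V')$, where $V'$ is totally definite and differs from $V$ exactly at $\tau$ and $v$.

\begin{cor}
In this situation, parts \textup{(1)} and \textup{(2)} of Theorem~\ref{A} hold. If $n\geq5$, then each component of $X_K$ has the same fundamental group as its basic locus, and
\[
\widehat\Lambda_i\cong\widehat\Gamma_i,\qquad\mathcal C(\Lambda_i)\cong\mathcal C(\Gamma_i).
\]
\end{cor}

\begin{proof}
The Hodge cocharacter is nontrivial only on the factor at $v$. Both $V_v$ and $V'_v$ are isotropic, since $n\geq3$. Up to a central cocharacter, the non-basic Newton points are
\[
\Bigl(\underbrace{\tfrac1{2j},\dots,\tfrac1{2j}}_{j},0,\dots,0,
\underbrace{-\tfrac1{2j},\dots,-\tfrac1{2j}}_{j}\Bigr),
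\qquad1\leq j\leq\lfloor n/2\rfloor;
\]
see \cite[\S3]{BW06}. Their pairings with $2\rho$ are $n-j$. Hence $c=\lceil n/2\rceil$, and the assertions follow from Theorems~\ref{A} and~\ref{B} and Corollary~\ref{kernel}.
\end{proof}

\begin{rem*}
Suppose that $n=3$ and that $v$ is the only place of $F$ above $p$. Then $c=2$. The group $\Lambda_i$ is a cocompact lattice acting on a tree, so it has a free subgroup of finite index. The group $\Gamma_i$ is an irreducible lattice of higher rank, so all its subgroups of finite index have finite abelianization \cite[Chapter~IV]{Mar91}. In this case $r_i$ is not injective.
\end{rem*}

\end{document}
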